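\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sphere}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Rigidity of leaf spaces]{A Rigidity Theorem for Leaf Spaces: Invariant Theory Determines the Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

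\begin{document}

\begin{abstract}
We prove that two orbit spaces of orthogonal representations of compact groups are isometric as soon as they are diffeomorphic. The same conclusion holds if their complexified algebras of invariants admit an isomorphism that respects the boundary, even one that preserves neither the grading nor the real structure. Both results are proved for all infinitesimal singular Riemannian foliations with closed leaves and, more generally, for infinitesimal manifold submetries. In particular, a leaf space is a smooth orbifold only if it is a Riemannian orbifold.
\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$ acting orthogonally on a Euclidean space $V$, the orbit space $V/G$ is a very rigid object. By a theorem of Strub \cite{Str82}, its smooth structure determines $G$ up to conjugacy, and hence determines its metric. By a theorem of Prill \cite{Pri67}, the same is true of the abstract algebra $\C[V]^G$, provided $G$ contains no reflections. For infinite compact groups the representation cannot be recovered in general, since representations of different dimensions can have the same orbit space. The natural object to recover is then the metric space $V/G$, which Gorodski and Lytchak \cite{GL14} take as the main invariant of a representation.

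\emph{Singular Riemannian foliations} and \emph{manifold submetries} are decompositions of a Riemannian manifold into equidistant submanifolds, called \emph{leaves}, which need not be orbits of a group (cf.\ Section \ref{SS:defs}). Their local models are decompositions $\F$ of a Euclidean space $V$ that have the origin as a leaf. We call these \emph{infinitesimal}, and always assume their leaves to be closed. The algebra $A$ of polynomials constant on the leaves plays the role of the algebra of invariants \cite{LR18,MR20b}, and much of the recent theory consists of translating between $A$ and the geometry of the leaf space $X=V/\F$. As a subalgebra of $\R[V]$, it determines $\F$. Using Weyl's law, Lin, Mendes and Radeschi \cite[Theorem C]{LMR23} showed that one metric invariant survives when the embedding is forgotten: for a singular Riemannian foliation, the Hilbert series of $A$ determines the volume of the unit sphere of $X$.

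We show that the entire metric survives. A function on $X$ is called \emph{smooth} if its pull-back to $V$ is smooth, and this defines diffeomorphisms between leaf spaces. An isometry $X\to X'$ is called \emph{polynomial} if it induces a graded isomorphism $A'\to A$. The first main result is the following:

\begin{mainthm}\label{MT:smooth}
Let $(V,\F)$ and $(V',\F')$ be infinitesimal manifold submetries, for example the orbit decompositions of two representations of compact groups. If the leaf spaces $X$ and $X'$ are diffeomorphic, then they are isometric.

More precisely, let $\Phi$ be a diffeomorphism between neighborhoods of the vertices, with $\Phi(0)=0$. Then the maps $x\mapsto\lambda^{-1}\Phi(\lambda x)$ converge, as $\lambda\to0^+$, to a map $J\circ S$. Here $J\colon X\to X'$ is a polynomial isometry, and $S$ is induced by a positive definite endomorphism of $V$ that permutes the leaves.
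\end{mainthm}

This goes in the direction opposite to the question of Alexandrino and Lytchak \cite[Question 1.1]{AL11}, whether the metric of a quotient determines its smooth structure; see also \cite{AR15}. Besides finite groups, the first assertion was known for circle actions \cite{CDGMW}, and for the classes of representations discussed below.

Far less than the smooth structure is needed. Let $Z=\Spec(A\otimes\C)$, and let $D\subset Z$ be the Zariski closure of the boundary of the Alexandrov space $X$. In the homogeneous case $Z$ is the categorical quotient $V_\C/\!\!/G_\C$, and for a finite reflection group $D$ is the discriminant.

\begin{mainthm}\label{MT:algebraic}
Let $(V,\F)$ and $(V',\F')$ be infinitesimal manifold submetries. If there is an isomorphism of complex varieties $Z\to Z'$ taking $D$ onto $D'$, then there is a polynomial isometry $X\to X'$.

In particular, if $X$ and $X'$ have no boundary, and $A\otimes\C$ and $A'\otimes\C$ are isomorphic as abstract $\C$-algebras, then $X$ and $X'$ are isometric.
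\end{mainthm}

The isomorphism is not assumed to respect the gradings, the real structures, or the dimensions of the leaves. The condition on $D$ cannot be omitted, and the conclusion cannot be improved to an equivalence between $\F$ and $\F'$; see Section \ref{SS:examples}.

The closest earlier work is due to Schwarz, who treated finite groups in \cite{Sch09} and multiples of adjoint representations in \cite{Sch13}. In \cite{Sch14} he proved that a representation is determined by its categorical quotient within two classes: the $2$-principal representations of tori, and the $4$-principal representations containing the adjoint representation of the semisimple part. He also proved there that isomorphic quotients of admissible representations are isomorphic as graded varieties. These results rest on lifting maps or differential operators to $V$, and the hypotheses in \cite{Sch14} exclude boundary. To the best of our knowledge, Theorems \ref{MT:smooth} and \ref{MT:algebraic} are new for general representations, and nothing similar was known for inhomogeneous foliations.

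Passing to slices, we obtain:

\begin{mainthm}\label{MT:manifolds}
Let $X$ and $X'$ be quotients of complete Riemannian manifolds by closed groups of isometries, or by singular Riemannian foliations with closed leaves.
\begin{enumerate}[(a)]
\item If $\Phi\colon X\to X'$ is a diffeomorphism, then the tangent cones $T_xX$ and $T_{\Phi(x)}X'$ are isometric for every $x\in X$.
\item If $X$ is diffeomorphic to an orbifold, then it is isometric to a Riemannian orbifold.
\end{enumerate}
\end{mainthm}

A few words about the proofs are in order. The metric of $X$ is encoded in the biderivation $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$ of $A$. Call a derivation or symmetric biderivation $B$ of $A\otimes\C$ \emph{tangent} if it takes values in the ideal of $D$ whenever one of its arguments lies in that ideal. Say that $B$ has \emph{degree} $j$ if it raises total degree by $j$. Thus $\Gamma$ is tangent of degree $-2$. The key step is to show that it is essentially the only such object:

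\begin{mainthm}\label{MT:tensors}
Let $(V,\F)$ be an infinitesimal manifold submetry.
\begin{enumerate}[(a)]
\item There are no non-zero tangent derivations of degree less than $-1$. Those of degree $-1$ are directional derivatives $\partial_e$, where $\langle e,x\rangle\in A\otimes\C$.
\item There are no non-zero tangent symmetric biderivations of degree less than $-2$. Those of degree $-2$ have the form $\Gamma_Q(f,g)=\langle Q\nabla f,\nabla g\rangle$, where $Q$ is symmetric and $\langle Qx,x\rangle\in A\otimes\C$.
\end{enumerate}
\end{mainthm}

To prove this we evaluate $B$ on the velocity of a horizontal line, which gives a rational function of one variable. Tangency rules out real poles, and a stationary phase argument rules out complex ones, so the function is determined by its behavior at infinity. Restricting to geodesics is suggested by \cite[Section 1.2]{AL11}. The stationary phase argument replaces the theory of Kempf and Ness \cite{KN79}, which is not available without a group.

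Theorem \ref{MT:tensors} allows us to replace any isomorphism by a graded one that preserves $\Gamma$. As in \cite{Sch09,Sch14}, the graded isomorphism is obtained by taking leading terms. For Theorem \ref{MT:algebraic} it remains to match the two real structures. We adapt Cartan's proof of the conjugacy of compact real forms. The necessary positivity comes from a minimum principle, on $X$, for the Laplacian of the \emph{other} space $V'$.

The paper is organized as follows. Section \ref{S:prelim} collects facts about basic polynomials, the boundary, and horizontal lines. Theorem \ref{MT:tensors} is proved in Section \ref{S:lines}, Theorem \ref{MT:smooth} in Section \ref{S:graded}, and Theorem \ref{MT:algebraic} in Section \ref{S:real}. Section \ref{S:applications} contains the proof of Theorem \ref{MT:manifolds}, further applications and examples. Section \ref{S:note} describes what is left open.

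\section{Preliminaries}\label{S:prelim}

\subsection{Manifold submetries and basic polynomials}\label{SS:defs}
Let $V$ be a Euclidean space of dimension $n$. An \emph{infinitesimal manifold submetry} is a partition $\F$ of $V$ into equidistant compact submanifolds, possibly disconnected, one of which is $\{0\}$. The leaf space $X=V/\F$ is an Alexandrov space and a metric cone. We write $k=\dim X$, and denote by $\sigma\colon V\to X$ the projection, by $L_p$ the leaf through $p$, and by $\nu_p$ its normal space at $p$. A function is \emph{basic} if it is constant on the leaves, and $A=\bigoplus_d A_d$ is the algebra of basic polynomials. Primes indicate the corresponding objects for $(V',\F')$.

We use the following facts from \cite[Theorems A and 23, Section 3, Appendix B]{MR20b} and \cite[Theorem 1.3]{KL22}.

\begin{enumerate}[(F1)]
\item The algebra $A$ is graded, finitely generated, and separates the leaves. It contains $r^2=|x|^2$ and is preserved by $\Delta=\sum_i\partial_i^2$. There is an $A$-linear projection $\R[V]\to A$.
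\item A line orthogonal to one leaf is orthogonal to every leaf it meets. Such lines are called \emph{horizontal}.
\item For every $p$, the differential of $\sigma$ restricts to an infinitesimal manifold submetry $\sigma_p\colon\nu_p\to T_{\sigma(p)}X$, the \emph{slice} at $p$. Given a leaf $L$, points $p,p'\in L$, and sufficiently short normal vectors $u,u'$ at these points, one has $\sigma(p+u)=\sigma(p'+u')$ if and only if $\sigma_p(u)=\sigma_{p'}(u')$. The closest-point projection from any nearby leaf to $L$ is a surjective submersion.
\end{enumerate}

Put $\A=A\otimes\C$, and extend $\langle\,,\rangle$ complex bilinearly. By (F1), $\A$ is a direct summand of a polynomial ring, hence normal, and non-zero scalars permute the leaves. Homogeneous generators of $A$ define a proper map $\varphi\colon V\to\R^N$. It identifies $X$ with a closed semialgebraic set of real points of $Z=\Spec\A$.

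Since $\Delta(fg)=f\Delta g+g\Delta f+2\Gamma(f,g)$, the algebra $A$ is closed under $\Gamma$. The Euler derivation is $E=\frac12\Gamma(r^2,\cdot)$. For $f\in A_d$, the constant coefficient operator $f(\partial)$ is a multiple of the $d$-fold commutator of $\Delta$ with multiplication by $f$, so it preserves $A$.

Let $\J$ be the space of complex symmetric matrices $Q$ with $\langle Qx,x\rangle\in\A$. Closure under $\Gamma$ shows that $\J$ is a Jordan algebra (cf.\ \cite{MR20a}), so it contains all polynomials in any of its elements.

\begin{lemma}\label{L:approx}
\begin{enumerate}[(a)]
\item If $\chi$ is a continuous basic function with compact support, then the homogeneous components of $\hat\chi(z)=\int_Ve^{\langle z,y\rangle}\chi(y)\,dy$ belong to $\A$.
\item A smooth basic function on an open union of leaves is a $C^\infty$-limit, on compact sets, of elements of $A$.
\end{enumerate}
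\end{lemma}
\begin{proof}
By the Stone--Weierstrass theorem, continuous basic functions are locally uniform limits of basic polynomials. Let $\eta$ be a smooth radial function with compact support.

For (a) it is thus enough to consider $\chi=f\eta$ with $f\in\A$. Then $\hat\chi=f(\partial)\hat\eta$, and $\hat\eta$ is a power series in $r^2$.

For (b), after multiplying by a cut-off function of $\varphi$, we may assume that the function is defined on all of $V$. If $f\in A$, then $f*\eta$ is a linear combination of the $\Delta^jf$, and so lies in $A$. Hence the convolution of any continuous basic function with $\eta$ is a $C^\infty$-limit of elements of $A$. Now let $\eta$ run through an approximate identity.
\end{proof}

\begin{lemma}\label{L:distance}
A graded isomorphism $A'\to A$ that preserves $r^2$ and $\Gamma$, and induces a bijection $X\to X'$, induces an isometry.
\end{lemma}
\begin{proof}
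It is enough to show that, for $|x|,|y|<R$,
\[
d(\sigma(x),\sigma(y))=\sup\{f(x)-f(y)\mid f\in A,\ \Gamma(f,f)\le1\text{ on }\{r\le R\}\}.
\]
Each such $f$ is $1$-Lipschitz on a ball containing both leaves, which gives one inequality. For the other, mollify the basic $1$-Lipschitz function $\dist(\cdot,L_y)$ with a radial kernel, and approximate the result in $C^1$ as in the previous proof.
\end{proof}

\subsection{Rank and boundary}
For $z\in V$, or $z\in V\otimes\C$, let $\G_z$ be the real, respectively complex, span of the vectors $\nabla f(z)$, $f\in A$. We call $\dim\G_z$ the \emph{rank} of $z$. By Lemma \ref{L:approx}(b), the gradient at $p\in V$ of any smooth basic function lies in $\G_p$.

\begin{lemma}\label{L:rank}
The rank of $p\in V$ is the dimension of the maximal Euclidean factor of $T_{\sigma(p)}X$.
\end{lemma}
\begin{proof}
A line through the vertex of $T_{\sigma(p)}X$ lifts to a line in $\nu_p$ all of whose points are leaves of $\sigma_p$, and conversely. Hence $\sigma_p$ splits off the Euclidean factor, and the $\sigma_p$-basic linear functions are the pull-backs of the linear functions on this factor. By (F3), $\langle\nabla f(p),\cdot\rangle$ is such a function for each $f\in A$.

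Conversely, a linear function of norm one on the Euclidean factor pulls back, at each $p'\in L_p$, to $\langle v(p'),\cdot\rangle$ for a unit vector $v(p')\in\nu_{p'}$. For small $\epsilon$, the points $p'+\epsilon v(p')$ form one leaf. Its projection to $L_p$ is a bijective submersion, so $v$ is smooth. Therefore
\begin{equation}\label{E:s}
s(p'+u)=\langle v(p'),u\rangle,\qquad p'\in L_p,\ u\in\nu_{p'},
\end{equation}
is a smooth basic function near $L_p$. Its gradient at $p$ is $v(p)$, so $v(p)\in\G_p$.
\end{proof}

The maximal rank is thus $k$, and $\dim Z=k$. Points of rank $k$ are called \emph{regular}. They form the complement of a proper algebraic subset of $V$, and $\G_p=\nu_p$ at each of them.

Points of rank $k-1$ are called \emph{wall points}. At these the tangent cone is a half-space, and the closure of their image is the boundary of $X$. Let $I\subset\A$ be the homogeneous ideal of polynomials vanishing at all wall points, so that $D$ is the zero set of $I$.

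At a wall point $p$ we have $\nu_p=\G_p\oplus\R^{m+1}$, and the leaves of $\sigma_p$ are the products of a point of $\G_p$ with a sphere centered at the origin of $\R^{m+1}$. We call $m\ge0$ the \emph{multiplicity} of $p$. On a small tube around $L_p$, let $s_1,\dots,s_{k-1}$ be the functions \eqref{E:s} given by an orthonormal basis of $\G_p$, and put
\[
\delta=\dist(\cdot,L_p)^2-\sum_i s_i^2,\qquad \Sigma=\{\delta=0\}.
\]
Then $\Sigma$ is a submanifold of codimension $m+1$, and $\Hess\delta(p)$ is twice the projection onto $\R^{m+1}$.

\begin{lemma}\label{L:wall}
\begin{enumerate}[(a)]
\item Every smooth basic function on the tube is a smooth function of $(s,\delta)$. The points of $\Sigma$ are wall points of multiplicity $m$, and all other points of the tube are regular.
\item A smooth basic function $g$ vanishing on $\Sigma$ has the form $g=u\delta$, with $u$ smooth and basic. The number $\kappa_g(p)=u(p)$ satisfies
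\[
\Delta g(p)=2(m+1)\kappa_g(p),\qquad \kappa_{\Gamma(g,g)}(p)=4\kappa_g(p)^2.
\]
\item There is a real $g\in I$ with $\kappa_g(p)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the slice, a basic function is invariant under the orthogonal group of $\R^{m+1}$. Whitney's theorem on even functions \cite{Whi43} and (F3) give the first claim. The gradients of $s_1,\dots,s_{k-1},\delta$ are independent off $\Sigma$, and $\nabla\delta=0$ on $\Sigma$. This proves (a), and (b) follows by computing Hessians at $p$.

For (c), choose $f_1,\dots,f_k\in A$ that are $C^2$-close to $s_1,\dots,s_{k-1},\delta$, and let $g=\det(\Gamma(f_i,f_j))$. This vanishes at all non-regular points, so $g\in I$. The Jacobian of $(f_1,\dots,f_k)$ with respect to $(s,\delta)$ is non-zero at $p$. Since $\Gamma(s_i,\delta)=O(\delta)$, the Gram determinant of $(\nabla s,\nabla\delta)$ is $\delta(4+o(1))$ near $p$. Hence $\kappa_g(p)\neq0$.
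\end{proof}

The image of the set of wall points is locally a $(k-1)$-dimensional semialgebraic manifold, so $D$ has pure dimension $k-1$. By (b), elements of $I$ have zero gradient at wall points, so $\Gamma$ is tangent. In particular, for $T\in\J$, the linear vector field $\partial_{Tx}$ is a tangent derivation, and composition with $\exp T$ preserves $\A$ and $I$.

The multiplicities can be read off algebraically from $\Delta$:

\begin{lemma}\label{L:mult}
Let $D_0$ be a component of $D$, and let $g\in\A$ generate the maximal ideal of the discrete valuation ring $\mathcal O$ of $Z$ along $D_0$. Then $\Gamma(g,g)/g$ is a unit of $\mathcal O$, and $2g\Delta g/\Gamma(g,g)$ restricts to the constant $m+1$ on $D_0$. Here $m$ is the multiplicity of any wall point lying over $D_0$ and over no other component.
\end{lemma}
\begin{proof}
Let $p_0$ be such a wall point. The image of any neighborhood of $p_0$ in $\Sigma$ is Zariski dense in $D_0$. Take $g_0\in I$ with $\kappa_{g_0}(p_0)\ne0$, and write $g_0=ag$ and $\Gamma(g,g)=bg$ with $a,b\in\mathcal O$. For $p\in\Sigma$ near $p_0$ and outside a proper subvariety, $a$ and $b$ are defined at $p$, and $0\ne\kappa_{g_0}(p)=a(p)\kappa_g(p)$. By Lemma \ref{L:wall}(b), $b(p)=4\kappa_g(p)\ne0$ and $2\Delta g(p)/b(p)=m+1$.
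\end{proof}

\subsection{Generic horizontal lines}
The set $\mathcal N=\{(x,w)\mid x\text{ regular},\ w\in\nu_x\}$ is a semialgebraic manifold of dimension $n+k$. Fix a semialgebraic set $Y\subset X$ of dimension at most $k-2$ that contains the images of all points of rank at most $k-2$. Such sets exist by the semialgebraic Sard theorem. Call $(x,w)\in\mathcal N$ \emph{generic} if $w$ is a regular point of $V$ and the line $x+tw$ avoids $\sigma^{-1}(Y)$.

\begin{lemma}\label{L:generic}
Generic pairs are dense in $\mathcal N$. For a generic pair, $x+tw$ is regular except at finitely many \emph{crossing times} $t_j$, whose number is bounded independently of the pair. Each $p=x+t_jw$ is a wall point, and $w\notin\G_p$.
\end{lemma}
\begin{proof}
The pairs $(p,w)$ with $\sigma(p)\in Y$ and $w\in\nu_p$ form a semialgebraic set. Its fibers over $Y$ are normal bundles of leaves, which have dimension $n$. By (F2), the pairs in $\mathcal N$ whose line meets $\sigma^{-1}(Y)$ therefore form a set of dimension at most $n+(k-2)+1<\dim\mathcal N$. Moreover $x\in\nu_x$, so the non-regular vectors form a proper algebraic subset of $\nu_x$. This proves density.

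The crossing times are roots of a Gram determinant of $k$ generators that does not vanish at $x$, so their number is bounded. If $w\in\G_p$, then a segment of the line would lie in $\Sigma$, which is impossible.
\end{proof}

\section{Derivations along horizontal lines}\label{S:lines}

The goal of this section is to prove Theorem \ref{MT:tensors}.

\subsection{Complex points}
We first show that a complexified horizontal line meets no new singularities. In the homogeneous case this reflects the fact that $x+iu$, with $u$ normal to the orbit of $x$, is a minimal vector in the sense of \cite{KN79}.

\begin{proposition}\label{P:complex}
If $(x,w)\in\mathcal N$ and $t\in\C\setminus\R$, then $x+tw$ has rank $k$.
\end{proposition}
\begin{proof}
The rank is at most $k=\dim Z$, and is invariant under non-zero complex scalars. A suitable multiple of $x+tw$ has the form $z=x+iu$, with $u\in\operatorname{span}(x,w)\subset\nu_x$. Choose $h\in A$ with $\nabla h(x)=u$.

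Suppose $e\in V\otimes\C$ is orthogonal to $\G_z$. By homogeneity, $\partial_ef(\lambda z)=0$ for all $f\in\A$ and all $\lambda>0$. Let $a$ be a smooth basic function with compact support, and apply Lemma \ref{L:approx}(a) to $\chi=a\,e^{-\lambda(r^2/2+ih)}$. We obtain
\begin{equation}\label{E:oscillatory}
\int_V\langle e,y\rangle\,a(y)\,e^{-\lambda\psi(y)}\,dy=0,\qquad \psi(y)=\tfrac12|y|^2+ih(y)-\langle z,y\rangle.
\end{equation}
The real part of $\psi$ is $\frac12|y-x|^2$ up to a constant. The only critical point of $\psi$ is $x$, and its Hessian there is the invertible matrix $M=\Id+i\Hess h(x)$. By the method of stationary phase \cite[Theorem 7.7.5]{Hor}, for $b\in C^\infty_c(V)$,
\[
\int_Vb\,e^{-\lambda\psi}=c_\lambda\left(b(x)+\lambda^{-1}\Lambda(b)+O(\lambda^{-2})\right),\qquad c_\lambda\ne0.
\]
Here $\Lambda(b)=\frac12\tr(M^{-1}\Hess b(x))$ whenever $b$ vanishes to second order at $x$.

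Let $\eta$ be a radial cut-off function equal to $1$ near $x$. Taking $a=\eta$ in \eqref{E:oscillatory} gives $\langle e,x\rangle=0$. Taking next $a=(f-f(x))\eta$, with $f\in A$, gives $\langle M^{-1}e,\nabla f(x)\rangle=0$. So $M^{-1}e$ is orthogonal to $\nu_x$. Hence the orthogonal complement of $\G_z$ has dimension at most $n-k$.
\end{proof}

\subsection{A rational function}
Let $B$ be a derivation ($\ell=1$) or a symmetric biderivation ($\ell=2$) of $\A$, of degree $j$. At a regular point $x$ it induces a linear, respectively quadratic, function $B_x\colon\nu_x\to\C$, characterized by
\[
B_x(\nabla f(x))=B(f)(x),\qquad\text{respectively}\qquad B_x(\nabla f(x))=B(f,f)(x).
\]
Indeed, choose $f_1,\dots,f_k\in A$ with independent gradients at $x$. They form a transcendence basis, so each $f\in A$ satisfies $df=\sum c_i\,df_i$ over the field of fractions, and $B$ respects this relation. By Cramer's rule, the $c_i$ have denominator $\det(\Gamma(f_i,f_l))$, which is non-zero at $x$. Thus $B_x$ is well defined and smooth in $x$. Comparing degrees gives $B_{\lambda x}=\lambda^{j+\ell}B_x$.

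\begin{lemma}\label{L:rational}
Let $(x,w)$ be generic, and put $\beta(t)=B_{x+tw}(w)$.
\begin{enumerate}[(a)]
\item $\beta$ is a rational function, and has no poles in $\C$ other than crossing times.
\item $t^{-j-\ell}\beta(t)\to B_w(w)$ as $t\to\infty$.
\item If $B$ is tangent, then $\beta$ is a polynomial.
\item Suppose $\ell=1$. Let $p$ be the wall point at a crossing time, and let $g\in A$ vanish on the wall near $p$, with $\kappa_g(p)\ne0$. Then $\beta$ has at most a simple pole at that time, with residue $B(g)(p)/2\kappa_g(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\gamma(t)=x+tw$, and suppose $t_0\in\C$ is not a crossing time. By Proposition \ref{P:complex}, there are $f_1,\dots,f_k\in A$ whose gradients at $\gamma(t_0)$ are independent. For all but finitely many real $t$, their gradients at $\gamma(t)$ span $\nu_{\gamma(t)}$, which contains $w$. Hence $w=\sum c_i(t)\nabla f_i(\gamma(t))$, with $c_i$ rational and regular at $t_0$. So $\beta$ equals $\sum c_i\,B(f_i)\circ\gamma$, respectively $\sum c_ic_l\,B(f_i,f_l)\circ\gamma$, and is regular at $t_0$.

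(b) We have $\beta(t)=t^{j+\ell}B_{w+x/t}(w)$ for large real $t$, and $w$ is a regular point.

(c), (d) Shift the parameter so that $\gamma(0)=p$ is a wall point. Choose $f_1,\dots,f_{k-1}\in A$ whose gradients span $\G_p$, and let $g$ be as in (d). Along $\gamma$ the function $\delta$ is a positive multiple of $t^2$, because $w\notin\G_p$. By Lemma \ref{L:wall},
\[
\Gamma(g,f_i)=O(t^2),\qquad \Gamma(g,g)=(4\kappa_g(p)+O(t))\,g,\qquad \langle\nabla g,w\rangle=(2/t+O(1))\,g.
\]
So the vectors $\nabla f_i$ and $\nabla g/|\nabla g|$ are uniformly independent near $t=0$, and
\[
w=\sum_i a_i\nabla f_i+a\nabla g,\qquad a_i=O(1),\qquad a=\frac1{2\kappa_g(p)\,t}+O(1).
\]
This gives (d). If $B$ is tangent, take $g\in I$. Then all values of $B$ with $g$ as an argument lie in $I$, and so are $O(t^2)$ along $\gamma$. Hence $\beta$ is bounded near $t=0$, which proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{MT:tensors}}
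Let $B$ be tangent, and let $(x,w)$ be generic. By Lemma \ref{L:rational}, $\beta$ is a polynomial of degree at most $j+\ell$. If $j<-\ell$, then $B_x(w)=\beta(0)=0$. By density $B=0$.

If $j=-\ell$, then $\beta$ is constant, so $B_x(w)=B_w(w)$. Since $w=\frac12\nabla r^2(w)$, this says that $B_x(w)=q(w)$, where
\[
q=\tfrac12B(r^2)\in\A_1,\qquad\text{respectively}\qquad q=\tfrac14B(r^2,r^2)\in\A_2.
\]
By density this holds on all of $\mathcal N$. Write $q=\langle e,x\rangle$, respectively $q=\langle Qx,x\rangle$, and take $w=\nabla f(x)$. We get $B=\partial_e$, respectively $B=\Gamma_Q$. \qed

\section{Recovering the grading and the metric}\label{S:graded}

\subsection{Graded isomorphisms}

\begin{lemma}\label{L:graded}
Let $\phi\colon\A'\to\A$ be a graded isomorphism with $\phi(I')=I$. Then $\phi(r^2)=\langle Q^{-1}x,x\rangle$ for an invertible $Q\in\J$. Let $S=\exp(\frac12\log Q)$, where the logarithm is a polynomial in $Q$. Then $f\mapsto\phi(f)\circ S$ is a graded isomorphism $\A'\to\A$ that takes $I'$ to $I$ and preserves $r^2$ and $\Gamma$.
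\end{lemma}
\begin{proof}
The isomorphism $\phi$ carries $\Gamma'$ to a tangent biderivation of degree $-2$. By Theorem \ref{MT:tensors} this is $\Gamma_Q$ for some $Q\in\J$. Write $\phi(r^2)=\langle Q'x,x\rangle$ and $P=QQ'$.

The identity $\Gamma'(r^2,r^2)=4r^2$ becomes $Q'QQ'=Q'$, so $P^2=P$. The identity $\frac12\Gamma'(r^2,\cdot)=E$ becomes $\partial_{Px}=E$ on $\A$. Applied to $r^2$, it gives $P+P^T=2\Id$. An idempotent of trace $n$ is the identity, so $Q'=Q^{-1}$.

Composition with $S$ preserves $\A$ and $I$. As $S$ is symmetric and $S^2=Q$, it takes $\langle Q^{-1}x,x\rangle$ to $r^2$, and $\Gamma(f\circ S,g\circ S)=\Gamma_Q(f,g)\circ S$.
\end{proof}

Let $V^0=\{e\in V\mid\langle e,x\rangle\in A\}$. Since $\partial_e=\Gamma(\langle e,x\rangle,\cdot)$ preserves $A$ for $e\in V^0$, we have $A=\R[V^0]\otimes A^1$, where $A^1$ consists of the basic polynomials on $(V^0)^\perp$. Accordingly $Z=V^0_\C\times Z^1$. The derivations $\partial_e$ are tangent, so translations by $V^0_\C$ preserve $D$. Translations by $V^0$ induce polynomial maps of $X$ that are isometries.

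\subsection{Proof of Theorem \ref{MT:smooth}}
First we check that diffeomorphisms preserve the rank. Let $f$ be a germ of a smooth basic function vanishing on a leaf $L$. Then $\nabla f=0$ along $L$ if and only if $|f|\le g$ for some smooth basic germ $g$ vanishing on $L$: one can take $g=C\dist(\cdot,L)^2$, and any such $g$ vanishes to second order. The rank is the codimension of the space of these $f$ among all germs vanishing on $L$, so it is preserved.

In particular, wall points are preserved. The points of minimal rank are those of $V^0$, because elsewhere the gradient of the squared distance to $V^0$ is non-zero. So a diffeomorphism $X\to X'$, composed with a translation, fixes the vertex. It remains to prove the second assertion.

The function $r^2\circ\Phi$ is smooth, non-negative, and zero at the origin, hence at most $Cr^2$ nearby. The same holds for $\Phi^{-1}$. Thus for $f\in A'_d$ we have $f\circ\Phi=O(r^d)$, and
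\[
\phi(f)(x)=\lim_{\lambda\to0^+}\lambda^{-d}f(\Phi(\lambda x))
\]
is the Taylor term of degree $d$ of $f\circ\Phi$, an element of $A_d$. Applying this to generators, and using that $X'$ is closed in $\R^{N'}$, we see that the rescalings of $\Phi$ converge locally uniformly to a map $\Phi_0\colon X\to X'$. The rescalings of $\Phi^{-1}$ converge to its inverse. So $\phi$ is a graded isomorphism $A'\to A$ inducing the bijection $\Phi_0$. It takes $I'$ to $I$, because wall points form a cone.

The form $\phi(r^2)$ is real and positive definite. In Lemma \ref{L:graded} we may therefore take $S$ real and positive definite. Then $S$ permutes the leaves, and $J=\Phi_0\circ S$ is a polynomial isometry by Lemma \ref{L:distance}. Hence $\Phi_0=J\circ S^{-1}$ has the required form. \qed

\subsection{Arbitrary isomorphisms}
Over $\C$ the positivity of $r^2$ is lost, and we use Theorem \ref{MT:tensors} in its place.

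\begin{proposition}\label{P:filtration}
If $(Z,D)$ and $(Z',D')$ are isomorphic, then there is a graded isomorphism $\A'\to\A$ that takes $I'$ to $I$ and preserves $r^2$ and $\Gamma$.
\end{proposition}
\begin{proof}
Since $I$ is homogeneous, the homogeneous components of a tangent derivation or biderivation are tangent.

For $z\in Z$, consider the values at $z$ of all tangent derivations, a subspace of the Zariski tangent space. At the origin it has dimension $\dim V^0$, by Theorem \ref{MT:tensors}(a). By translation the same holds along $V^0_\C\times\{0\}$. At all other points the dimension is larger, since the Euler derivation of $A^1$ is tangent and does not vanish there. So $V^0_\C\times\{0\}$ is intrinsic to the pair $(Z,D)$. After a translation we have an isomorphism $\phi\colon\A'\to\A$ with $\phi(I')=I$ and $\phi(F'^1)=F^1$, where $F^d=\bigoplus_{e\ge d}\A_e$.

Let $q=\phi(r^2)$. For $e\in V^0$, the derivation $\phi^{-1}\partial_e\phi$ is tangent, so its components have degree at least $-1$, and it sends $r^2$ into $F'^1$. Hence $\partial_eq(0)=0$. The linear part of $q$ lies in $\A_1$, so it vanishes, and $q=\langle Q'x,x\rangle$ modulo $F^3$.

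Let $B$ and $\widetilde E=\frac12B(q,\cdot)$ be the images of $\Gamma'$ and of the Euler derivation of $\A'$. By Theorem \ref{MT:tensors}(b), $B$ is $\Gamma_Q$ plus terms of higher degree. Therefore $\widetilde E$ is $\partial_{Px}$ plus terms of positive degree, where $P=QQ'$. The quadratic part of the identity $\widetilde Eq=2q$ reads $Q'QQ'=Q'$, so $P$ is idempotent.

It follows that $\widetilde E$ preserves $F^{d+1}$, and that its eigenvalues on $\A/F^{d+1}$ lie in $\{0,\dots,d\}$. If $f\in\A'_e$ with $e>d$, then $\phi(f)$ is an eigenvector of $\widetilde E$ with eigenvalue $e$, so $\phi(f)\in F^{d+1}$. By symmetry, $\phi(F'^d)=F^d$ for all $d$. Taking leading terms gives a graded isomorphism that sends $I'$ to $I$, and Lemma \ref{L:graded} finishes the proof.
\end{proof}

\section{Real structures}\label{S:real}

In this section we prove Theorem \ref{MT:algebraic}. By Proposition \ref{P:filtration} we may identify $\A'$ with $\A$ so that the gradings, $I$, $r^2$ and $\Gamma$ agree. The algebra $\A$ then carries two complex conjugations $\tau,\tau'$, with fixed algebras $A,A'$, and two Laplacians $\Delta,\Delta'$. Each component of $D$ carries two multiplicities $m,m'$, which may differ.

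\subsection{Comparing the Laplacians}
The difference $\xi=\Delta'-\Delta$ is a derivation of degree $-2$. For each component of $D$, fix $g\in A$ as in Lemma \ref{L:mult}. Enlarge $Y$ by the intersections of distinct components and, on each component, by the points where $\Gamma(g,g)/g$ is not defined or $\Delta g$ vanishes. By Lemma \ref{L:mult} we still have $\dim Y\le k-2$.

\begin{lemma}\label{L:difference}
Let $h\in A$, and suppose $(x,\nabla h(x))$ is generic, with crossing times $t_j$. Let $m_j,m_j'$ be the multiplicities of the corresponding components of $D$, and put $\lambda_j=-1/t_j$. Then
\begin{equation}\label{E:difference}
\Delta'h(x)=\Delta h(x)+\sum_j(m_j'-m_j)\lambda_j.
\end{equation}
Moreover, both Laplacians commute with both conjugations.
\end{lemma}
\begin{proof}
Let $(x,w)$ be generic, and apply Lemma \ref{L:rational} to $\xi$. The function $\beta$ vanishes at infinity. At the wall point $p=x+t_jw$, the function $\Gamma(g,g)/g$ takes the value $4\kappa_g(p)\neq0$. By Lemma \ref{L:mult}, applied to $V$ and to $V'$, the residue at $t_j$ is
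\[
\frac{\Delta'g(p)-\Delta g(p)}{2\kappa_g(p)}=m_j'-m_j.
\]
So $\beta(t)=\sum_j(m_j'-m_j)/(t-t_j)$, and setting $t=0$ gives \eqref{E:difference}. In particular $\xi_x(w)$ is real for all $(x,w)\in\mathcal N$, so $\xi$ and $\Delta'$ commute with $\tau$. By symmetry, $\Delta$ commutes with $\tau'$.
\end{proof}

\subsection{A minimum principle}

\begin{lemma}\label{L:minimum}
If $f\in A$ attains its minimum over $V$ at $x_0$, then $\Delta'f(x_0)\ge0$.
\end{lemma}
\begin{proof}
Fix $T>0$. Along $L_{x_0}$ we have $\nabla f=0$ and $\Hess f\ge0$. So $\Hess f>-1/T$ on a closed tube $U$ around $L_{x_0}$.

Let $d$ be at least the degree of $f$ and of all the generators. The map $(x,h)\mapsto(x,\nabla h(x))\in\mathcal N$, defined for regular $x$ and $h\in A$ of degree at most $d$, is open. So we can find $(x,h)$ arbitrarily close to $(x_0,f)$ such that $(x,w)$ is generic, where $w=\nabla h(x)$. We may assume that $\Hess h>-1/T$ on $U$, and that $U$ contains the ball of radius $2T|w|$ around $x$.

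Let $t=t_j$ be a crossing time, $p=x+tw$, and $\lambda=-1/t$. Write $w=w_0+w_1\in\G_p\oplus\R^{m_j+1}$, with $w_1\ne0$. For each $\bar w=w_0+\bar w_1$ with $|\bar w_1|=|w_1|$, put $\bar x=p-t\bar w$. These points form an $m_j$-sphere through $x$. We claim that
\begin{equation}\label{E:sphere}
\nabla h(\bar x)-\nabla h(x)=\lambda(\bar x-x).
\end{equation}
For $a\in A$, the polynomials $s\mapsto a(p+sw)$ and $s\mapsto a(p+s\bar w)$ agree for small $s$ by (F3), hence for all $s$. At $s=-t$ this shows that $\bar x\in L_x$, and that
\[
\langle\nabla a(\bar x),\bar w\rangle=\langle\nabla a(x),w\rangle=\Gamma(a,h)(x)=\Gamma(a,h)(\bar x)=\langle\nabla a(\bar x),\nabla h(\bar x)\rangle.
\]
The point $\bar x$ is regular and $\bar w\in\nu_{\bar x}$ by (F2), so $\nabla h(\bar x)=\bar w$. This proves \eqref{E:sphere}.

We draw two conclusions. First, differentiating \eqref{E:sphere} along the sphere shows that the $\lambda_j$-eigenspace of $\Hess h(x)$ has dimension at least $m_j$. Second, $\lambda_j>-1/T$. For otherwise $0<t\le T$, and we can pick a point $\bar x\ne x$ of the sphere, even when $m_j=0$. Then $|\bar x-x|\le2T|w|$, so the segment from $x$ to $\bar x$ lies in $U$, and \eqref{E:sphere} contradicts $\Hess h>-1/T$.

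Now rewrite \eqref{E:difference} as
\[
\Delta'h(x)=\Big(\tr\Hess h(x)-\sum_jm_j\lambda_j\Big)+\sum_jm_j'\lambda_j.
\]
The $\lambda_j$ are distinct, so the bracket is a sum of at most $n$ eigenvalues of $\Hess h(x)$. The number of crossing times is bounded, and $0\le m_j'\le n'$. Therefore $\Delta'h(x)\ge-C/T$, with $C$ depending only on $\F$ and $\F'$. Let $(x,h)\to(x_0,f)$, and then $T\to\infty$.
\end{proof}

Let $\mu,\mu'\colon\A\to\C$ be the means over the unit spheres $\sphere V$ and $\sphere V'$. On $\A_d$, the functional $\mu'$ is zero for odd $d$, and is a positive multiple of $\Delta'^{\,d/2}$ for even $d$. The analogous statement holds for $\mu$. By Lemma \ref{L:difference}, both functionals are real on $A$ and on $A'$.

\begin{lemma}\label{L:positive}
If $f\in A$ is non-negative on $\sphere V$, then $\mu'(f)\ge0$.
\end{lemma}
\begin{proof}
Replace $f$ by its even part, and homogenize using powers of $r^2$. This does not change $\mu'(f)$, so we may assume that $f$ is homogeneous of even degree and non-negative on $V$.

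Choose $K$ with $2K>\deg f$, and put $\omega=1+r^{2K}$. Since $\Delta'\omega$ is a multiple of $r^{2K-2}$, there is $C>0$ with $\Delta'\omega<C\omega$ on $V$. For $\epsilon>0$ and $t\in[0,1]$, let
\[
v_t=e^{t\Delta'}f+\epsilon e^{Ct}\omega\in A.
\]
Then $\partial_tv_t>\Delta'v_t$. Moreover $v_0>0$, and $v_t>0$ outside a fixed ball. At a first zero of $v$ we would have $\partial_tv_t\le0\le\Delta'v_t$ by Lemma \ref{L:minimum}, a contradiction. So $v_1(0)>0$. Letting $\epsilon\to0$ gives $(e^{\Delta'}f)(0)\ge0$, and this number is a positive multiple of $\mu'(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{MT:algebraic}}
Let $\theta=\tau'\tau$. This is a graded $\C$-algebra automorphism of $\A$ that fixes $r^2$ and commutes with $\Delta$ and $\Delta'$. On $\A_d$, consider the Hermitian forms
\[
H'(f,g)=\mu'(f\cdot\tau'g),\qquad H(f,g)=\mu'(f\cdot\tau g)=H'(f,\theta g).
\]
The form $H'$ is the $L^2$ product on $\sphere V'$, so it is positive definite. The form $H$ is positive semidefinite by Lemma \ref{L:positive}. Hence the invertible map $\theta$ is diagonalizable with positive eigenvalues.

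The product of two eigenvectors of $\theta$ is an eigenvector for the product of the eigenvalues. So $\iota=\theta^{1/2}$ is again a graded automorphism. It fixes $r^2$ and commutes with both Laplacians, and therefore preserves $\Gamma$, $\mu$ and $\mu'$. From $\tau\theta\tau=\theta^{-1}$ we get $\tau\iota\tau=\iota^{-1}$, so that
\[
\iota\tau\iota^{-1}=\theta\tau=\tau'.
\]
Thus $\iota$ maps $A$ onto $A'$.

Suppose $f\in A$ is non-negative on $\sphere V$. For every $g\in A'$, Lemma \ref{L:positive} gives
\[
\mu'\big(\iota(f)\,g^2\big)=\mu'\big(f\,(\iota^{-1}g)^2\big)\ge0.
\]
By the Stone--Weierstrass theorem, $\iota(f)$ is non-negative on $\sphere V'$. The same argument with $V$ and $V'$ interchanged applies to $\iota^{-1}$.

A real point of $Z$ belongs to the compact set $\varphi(\sphere V)$ if and only if every element of $A$ that is non-negative on $\sphere V$ is non-negative at that point. Hence $\iota^{-1}$ induces a bijection between the unit spheres of $X$ and $X'$ and, being graded, a bijection $X\to X'$. By Lemma \ref{L:distance} it is an isometry. \qed

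\section{Applications and examples}\label{S:applications}

\subsection{Proof of Theorem \ref{MT:manifolds}}
By the Slice Theorem, the exponential map induces a diffeomorphism from a neighborhood of the vertex in $T_xX$ to a neighborhood of $x$ in $X$. See \cite[Section 1.2]{AL11} for group actions and \cite[Theorem A]{MR19} for foliations. The cone $T_xX$ is the leaf space of the slice, which is an infinitesimal manifold submetry. So (a) follows from Theorem \ref{MT:smooth}.

If $X$ is diffeomorphic to an orbifold, the same argument shows that each $T_xX$ is isometric to the quotient of $\R^k$ by a finite orthogonal group. Its regular part is flat, so the slice is polar. By \cite[Theorem 1.4]{LT10}, $X$ is a Riemannian orbifold. \qed

\subsection{Algebraic characterizations}
Theorem \ref{MT:algebraic} turns metric properties of $X$ into properties of the pair $(Z,D)$. Part (a) below shows in particular that the grading used in \cite{LMR23} to compute the volume is itself intrinsic.

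\begin{corollary}\label{C:intrinsic}
Let $(V,\F)$ be an infinitesimal manifold submetry.
\begin{enumerate}[(a)]
\item The pair $(Z,D)$ determines $A$ as a graded real algebra, and hence its Hilbert series.
\item If $X$ and $X'$ have no boundary and $Z\cong Z'$, then $\dim V=\dim V'$, and the two unit spheres have the same basic spectrum.
\item If $(Z,D)$ is isomorphic to $(Z_1\times Z_2,\,D_1\times Z_2\cup Z_1\times D_2)$, where $(Z_i,D_i)$ comes from an infinitesimal manifold submetry $\F_i$, then $\F$ is a product of two factors whose leaf spaces are isometric to those of $\F_1$ and $\F_2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is contained in Theorem \ref{MT:algebraic}. In (b) the derivation $\Delta'-\Delta$ is tangent of degree $-2$, so it vanishes by Theorem \ref{MT:tensors}. Thus $\iota$ intertwines the Laplacians, and $2n=\Delta r^2=\Delta'r^2=2n'$.

For (c), apply the proof of Theorem \ref{MT:algebraic} to $\F$ and $\F_1\times\F_2$. It gives $A=B_1\otimes B_2$ with $\Gamma(B_1,B_2)=0$, and $r^2=q_1+q_2$ with $q_i\in B_i$ and $\Gamma(q_i,q_i)=4q_i$. So $q_i=|P_ix|^2$ for complementary orthogonal projections $P_1,P_2$. Since $\Gamma(q_2,B_1)=0$, the elements of $B_1$ depend only on $P_1x$, and similarly for $B_2$. The leaves are therefore products, and Lemma \ref{L:distance} identifies the leaf spaces of the factors.
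\end{proof}

\subsection{Examples}\label{SS:examples}
The following examples show that the statements are sharp.

\begin{example}
The boundary cannot be ignored in Theorem \ref{MT:algebraic}. For every finite reflection group on $\R^k$, the variety $Z$ is $\C^k$, while the Weyl chambers are in general not isometric.
\end{example}

\begin{example}
The quotient $\C^2/\mathsf U(1)$ of the Hopf action is the cone over $\sphere^2(1/2)$. It is bi-Lipschitz homeomorphic to $\R^3$, and the unit spheres of the two cones are diffeomorphic. So Theorem \ref{MT:smooth} holds neither for bi-Lipschitz maps, nor for the compact spaces $\sphere V/\F$.
\end{example}

\begin{example}
Orthogonality is essential. By \cite[Section 2]{Sch14}, the representations of $\mathsf{SL}_{l-1}$ on $2l$ copies of $\C^{l-1}$ and of $\mathsf{SL}_{l+1}$ on $2l$ copies of $\C^{l+1}$, for $l\ge4$, have isomorphic quotients without strata of codimension one. Their generating invariants have different degrees, so the analogue of Corollary \ref{C:intrinsic}(a) fails.
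\end{example}

\begin{example}[Clifford foliations]
Let $P_0,\dots,P_a$ be a Clifford system on $\R^{2l}$, with $l\ge a+2$ and $a\geq1$. The algebra of the associated foliation is freely generated by $t=r^2$ and $q_i=\langle P_ix,x\rangle$, and $D$ is the quadric $t^2=\sum q_i^2$; see \cite{Rad14,MR20a}. The pair $(Z,D)$ does not depend on $l$, so it does not determine the foliation, or even $\dim V$.

Theorem \ref{MT:tensors} can be seen directly here. Let $B$ be tangent of degree $-2$ with $B(t,\cdot)=2E$, and write $B(q_i,q_j)=4t\delta_{ij}+c_{ij}$, with $c_{ij}$ linear in $(t,q)$. Tangency forces $\sum_iq_ic_{ij}=0$, so $c_{ij}=\sum_bc_{ijb}q_b$ with $c_{ijb}$ symmetric in $i,j$ and skew-symmetric in $i,b$. Hence $c_{ij}=0$. This recovers the metric of the cone over a hemisphere of $\sphere^{a+1}(1/2)$.
\end{example}

\section{A note on the total space}\label{S:note}

The results above concern the leaf space. They do not show that the foliation itself is rigid, in the sense that every continuous family of infinitesimal manifold submetries with a fixed leaf space consists of congruent ones. Nor do they settle the conjecture that every manifold submetry with connected leaves is a singular Riemannian foliation, see \cite{AL11,LMR23,LW24}. That conjecture predicts in particular that the slices along a leaf are congruent.

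The method stops at a definite place. The natural next step is to describe the tangent derivations of degree $0$. For these, Lemma \ref{L:rational} shows that $\beta$ is affine along each generic horizontal line, but the limit at infinity determines only its slope. The constant term is a function on the space of horizontal lines, and we do not know whether it always comes from a linear vector field on $V$.

\end{document}
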